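\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\arcosh}{arcosh}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Singularities in symplectic mean curvature flow]{Finite-time singularities in symplectic mean curvature flow}
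\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that symplectic mean curvature flow in $\CP^2$ can pinch off a neck in finite time, in every degree $d\ge2$ and with arbitrarily small K\"ahler angle. We also prove that, in any compact K\"ahler--Einstein surface, every isotopy class of closed embedded symplectic surfaces contains one whose flow becomes singular in finite time.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,g,J,\omega)$ be a compact K\"ahler--Einstein surface and $\Sigma$ a closed oriented real surface. The negative gradient flow of area for immersions $f:\Sigma\to X$ is \emph{mean curvature flow},
\begin{equation}\label{mcf}
\frac{\p f}{\p t}=H.
\end{equation}
The K\"ahler angle $\alpha$ is defined by $f^*\omega=\cos\alpha\,d\mu.$ The surface is \emph{symplectic} if $\cos\alpha>0,$ and holomorphic if $\cos\alpha\equiv1.$

The symplectic isotopy problem asks whether every embedded symplectic surface in $\CP^2$ can be deformed, through such surfaces, to an algebraic curve. Gromov \cite{gromov} proved this in degrees one and two, and Siebert and Tian \cite{sieberttian} up to degree seventeen. Since holomorphic curves minimize area, one may hope to obtain the deformation from (\ref{mcf}). This approach goes back to Chen and Tian \cite{chentian}, Chen and Li \cite{chenli}, and Wang \cite{wang}. These papers show that the flow preserves the symplectic condition and that it has no type-I singularities. The basic remaining question is whether a symplectic flow in $\CP^2,$ or in another positive K\"ahler--Einstein surface, must exist for all time.

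The answer is affirmative under additional hypotheses. Han and Li \cite{hanli} treated surfaces that are nearly holomorphic, with a threshold depending on the scale at which the initial surface is nearly flat. Han, Li, and Yang \cite{hanliyang} treated surfaces in $\CP^2$ satisfying a curvature pinching condition.

The singular examples known to us all come from Lagrangian geometry. An almost calibrated Lagrangian in a hyperk\"ahler four-manifold is symplectic for a rotated K\"ahler form. Thus the examples of Neves \cite{neves07} in $\C^2,$ and of Lotay and Oliveira \cite{lotayoliveira} in Gibbons--Hawking spaces, give singular symplectic flows. The structure and stability of Lagrangian neck pinches are studied in \cite{lss,sz}. This correspondence requires a Ricci-flat ambient space, and gives no information about $\CP^2.$

We answer the long-time existence question in the negative.

\begin{thm}\label{thm:pinch}
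For each $d\ge2,$ there are smooth algebraic curves $C\subset\CP^2$ of degree $d$ and diffeomorphisms $\Phi$ of $\CP^2,$ arbitrarily $C^\infty$-close to the identity, such that the flow of the symplectic surface $\Phi(C)$ becomes singular at a finite time $T.$ The surface stays embedded for $t<T,$ and converges as $t\nearrow T$ to a $C^1$-immersed symplectic surface with exactly one node.
\end{thm}

The curve $C$ depends on $\Phi.$ In particular, no smallness condition on the K\"ahler angle alone can ensure long-time existence. If we drop the control on the angle and the description of the singularity, there is no restriction on the ambient surface or on the isotopy class.

\begin{thm}\label{thm:all}
Let $\Sigma$ be a closed embedded symplectic surface in a compact K\"ahler--Einstein surface, and let $T_0>0.$ Then $\Sigma$ is isotopic, through embedded symplectic surfaces, to a surface whose flow becomes singular before time $T_0.$
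\end{thm}

This includes the class of a line in $\CP^2.$ Neither theorem bears on the truth of the isotopy conjecture itself, and we make no claim about generic initial data. The main technical result is Theorem \ref{thm:main}, from which Theorem \ref{thm:pinch} follows in the precise form of Corollary \ref{cor:pinch}.

The proof of Theorem \ref{thm:pinch} adapts an idea of Waldron \cite{waldron} from harmonic map flow. He splits the differential of a map in the neck region into angular and radial parts. The radial part is the difficult one, and he controls it by integrating a stress-energy identity in time, at the cost of the $L^2$ norm of the tension. We apply this scheme to the Gauss map of the surface, and use it in the opposite direction. The radial derivative of the Gauss map is forced upon the neck by its two sheets, and a flux identity converts it into the rate of change of the period of $z\,dw$ around the neck. The stress-energy identity bounds the remaining terms \emph{independently of the conformal length of the neck}. It follows that the suitably normalized period moves along a straight line in $\C,$ up to a small error, however thin the neck becomes. Since it cannot vanish on a smooth surface, a winding number argument produces the singularity.

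Theorem \ref{thm:all} is proved separately, in \S\ref{sec:all}, by a topological argument. It is a symplectic counterpart of a theorem of Neves \cite{neves13}, from whom we borrow the strategy of inserting a small piece that the flow cannot flatten smoothly. Our obstruction is different, and comes from a loop of immersions around a branch point.

\section{Technical results}

We write $\Sigma_t$ for a solution of (\ref{mcf}), $A$ for the second fundamental form, and $\|\cdot\|$ for the $L^2$ norm on the surface. Integrals are counted with multiplicity. Choose a positive orthonormal frame $e_1,\dots,e_4$ such that $e_1,e_2$ is a positive tangent frame. Let $I$ be the rotation of the normal bundle with $Ie_3=e_4,$ and put
$$N_j=A(e_j,e_2)-IA(e_j,e_1),\qquad |N|^2=|N_1|^2+|N_2|^2.$$
This is the derivative of the self-dual part of the Gauss map. We have (see Appendix \ref{app:flux})
\begin{equation}\label{HN}
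|H|^2\le2|N|^2,\qquad |d\cos\alpha|\le|N|\sin\alpha.
\end{equation}
If $\mathrm{Ric}=kg,$ then by \cite{chenli,wang},
\begin{equation}\label{angle}
(\p_t-\Delta)\cos\alpha=\left(|N|^2+k\sin^2\alpha\right)\cos\alpha.
\end{equation}
Hence symplectic immersions remain symplectic, and $\min\cos\alpha$ is nondecreasing if $k\ge0.$

Fix an isometric embedding $X\subset\R^n,$ and let
$$\Theta(\Sigma,y,\rho)=\frac1{4\pi\rho^2}\int_\Sigma e^{-|f-y|^2/4\rho^2}\,d\mu.$$
Let $\mathcal G$ denote the Gaussian weight in this integral, with $\rho^2=t_0-t.$ Huisken's monotonicity formula \cite{huisken}, in its Riemannian form \cite{wang,white}, reads
\begin{equation}\label{weighted}
\frac d{dt}\int\varphi\,\mathcal G\,d\mu=\int\big((\p_t-\Delta)\varphi-\mathcal D\varphi+O(|\varphi|)\big)\mathcal G\,d\mu,
\end{equation}
where $\mathcal D\ge0$ does not depend on $\varphi.$ In particular, for $t'\le t,$
\begin{equation}\label{mono}
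\Theta(\Sigma_t,y,\rho)\le e^{C(t-t')}\,\Theta\big(\Sigma_{t'},y,\sqrt{\rho^2+t-t'}\big).
\end{equation}

\begin{thm}[White \cite{white}]\label{thm:white}
There are $\eps_W,C>0,$ depending on $X,$ with the following property. Let $\rho_0\le\eps_W,$ and suppose that a smooth flow satisfies $\Theta(\Sigma_t,y,\rho)\le1+\eps_W$ whenever $|y-y_0|\le\rho_0,$ $\rho\le\rho_0,$ and $t_0-\rho_0^2\le t<t_0.$ Then $|A|\le C/\rho_0$ at all points with $|f-y_0|\le\rho_0/2$ and $t_0-\rho_0^2/4\le t<t_0.$
\end{thm}

From here until the end of \S\ref{sec:main}, $X=\CP^2.$ Let $x=(z,w)$ be affine coordinates with origin $o,$ and put $r=|x|,$ $B_\rho=\{r<\rho\},$ and $\omega=\frac i2\p\bar\p\log(1+r^2).$ On $B_1,$ we have
\begin{equation}\label{hess}
|\n r|^2=1+O(r^2),\qquad \n^2(r^2/2)=g+O(r^2).
\end{equation}

The stress-energy tensor of the area functional is the orthogonal projection onto $T\Sigma,$ and its divergence is $H.$ Contracting with an ambient vector field $Y$ gives
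\begin{equation}\label{stressdiv}
\dv(Y^\top)=\tr_\Sigma\n Y+\langle H,Y\rangle.
\end{equation}
For the radial field $Y=r\n r$ and a regular value $\rho\le1$ of $r|_\Sigma,$ this yields
\begin{equation}\label{stress}
\rho\int_{\Sigma\cap\p B_\rho}|\n^\top r|=\int_{\Sigma\cap B_\rho}\big(2+O(r^2)+\langle H,r\n r\rangle\big)\,d\mu.
\end{equation}
These classical formulas take the place of the stress-energy identity in \cite{waldron}.

Let $\Omega=dz\wedge dw.$ Then $\n\Omega=\vartheta\otimes\Omega$ for a smooth $1$-form $\vartheta=O(r).$ We shall study the following component of the Gauss map:
$$G=\Omega(e_1,e_2),\qquad\text{so that}\quad f^*\Omega=G\,d\mu.$$

\begin{lemma}\label{lemma:flux}
On $\Sigma\cap B_1,$ we have $|G|\le C\sin\alpha$ and $|dG|\le C(|N|+\sin\alpha).$ As $1$-forms on $\Sigma,$
\begin{equation}\label{flux}
\iota_H\Omega=*dG+2iG\,d\cos\alpha-i\,d(G\cos\alpha)-G\,(*\vartheta-i\cos\alpha\,\vartheta).
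\end{equation}
\end{lemma}

\begin{proof}
See Appendix \ref{app:flux}.
\end{proof}

Integrated over a loop around a neck, the first term of (\ref{flux}) gives the radial derivative of $G.$ The second term involves only angular derivatives, and we estimate it next. In both of the following propositions, $\delta>0$ is small and we assume
\begin{equation}\label{standing}
\cos\alpha\ge\tfrac12,\qquad\sin\alpha\le C\delta,\qquad\Area(\Sigma)\le C,\qquad\Area(\Sigma\cap B_\rho)\le C\rho^2\quad(\rho\le1).
\end{equation}

\begin{prop}\label{prop:angular}
Assume (\ref{standing}). For a regular value $\rho,$ let
$$\mathcal A(\rho)=\sum_\gamma\Big|\oint_\gamma G\,d\cos\alpha\Big|,$$
where $\gamma$ runs over the circles that make up $\{r=\rho\}\subset\Sigma.$ Then
$$\int_0^1\mathcal A(\rho)\,\frac{d\rho}\rho\le C\delta\left(\|N\|^2+\delta^2\right).$$
\end{prop}

\begin{proof}
Put
$$\ell(\rho)=\int_{\Sigma\cap\p B_\rho}(|N|+\delta),\qquad e(\rho)=\rho\int_{\Sigma\cap\p B_\rho}\frac{(|N|+\delta)^2}{|\n^\top r|},\qquad q(\rho)=\frac1{\rho^2}\int_{\Sigma\cap B_\rho}r|H|\,d\mu.$$
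On each circle we may subtract a constant from $G$ without changing the integral. Hence (\ref{HN}) and Lemma \ref{lemma:flux} give $\mathcal A\le C\delta\min(\ell,\ell^2).$ By H\"older's inequality and (\ref{stress}), we have $\ell^2\le C(1+q)e.$ If $q\le1,$ this gives $\ell^2\le Ce.$ If $q\ge1,$ it gives $\ell\le C\sqrt{qe}\le C(e+q^2).$ In either case,
$$\mathcal A\le C\delta\,(e+q^2).$$
The coarea formula gives $\int_0^1e\,d\rho/\rho\le C(\|N\|^2+\delta^2).$ Finally, $q^2\le C\rho^{-2}\int_{B_\rho}r^2|H|^2\,d\mu,$ so $\int_0^1q^2\,d\rho/\rho\le C\|H\|^2$ by Fubini's theorem.
\end{proof}

\begin{prop}\label{prop:dissipation}
Suppose that a flow satisfies (\ref{standing}) for $0\le t<t_1\le1.$ Then, for $\rho\le\frac12,$
$$\int_0^{t_1}\|N\|^2\,dt\le C\delta^2,\qquad\int_0^{t_1}\!\!\int_{\Sigma_t\cap B_\rho}|N|^2\,d\mu\,dt\le\frac{C\delta^2}{|\log\rho|}.$$
\end{prop}

\begin{proof}
The function $v=1-\cos\alpha$ satisfies $0\le v\le C\delta^2,$ $|dv|\le C\delta|N|,$ and $(\p_t-\Delta)v\le-\frac12|N|^2.$ For an ambient cutoff $\varphi,$ it follows that
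$$\frac d{dt}\int\varphi^2v\,d\mu\le-\frac14\int\varphi^2|N|^2\,d\mu+C\delta^2\int|\n\varphi|^2\,d\mu.$$
For the first estimate take $\varphi=1.$ For the second take a logarithmic cutoff, equal to $1$ on $B_\rho$ and supported in $B_{\sqrt\rho}.$ By (\ref{standing}), it has $\int\varphi^2\,d\mu\le C\rho$ and $\int|\n\varphi|^2\,d\mu\le C/|\log\rho|.$
\end{proof}

\section{Main Theorem}\label{sec:main}

Let $\Gamma$ be the group of order three generated by the isometry
$$(z,w)\mapsto(e^{2\pi i/3}z,\,e^{-2\pi i/3}w).$$
Fix $d\ge2.$ There is a $\Gamma$-invariant polynomial $P=zw+O(r^3)$ of degree $d$ whose projective zero locus is smooth away from $o.$ For $d=2,$ take $P=zw.$ For $d\ge3,$ take a general linear combination of the monomials $z^aw^b$ with $a\equiv b\pmod3$ and $0<a+b\le d.$ The base points of this linear system are among the three coordinate points. The system contains one of $z^d,$ $z^{d-1},$ $z^{d-1}w,$ and likewise with $z$ and $w$ exchanged. So its general member is nonsingular at the two coordinate points at infinity, and Bertini's theorem applies elsewhere.

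Let $C_\eps$ be the projective curve $\{P=\eps\},$ which is smooth for small $\eps\ne0.$ Choose a $\Gamma$-invariant vector field on $\CP^2$ equal to $(0,\bar z/2)$ on $B_2,$ and let $\Phi_\delta$ be its flow. Thus, for small $\delta,$
\begin{equation}\label{Phi}
\Phi_\delta(z,w)=\left(z,\,w+\tfrac12\delta\bar z\right)\quad\text{on }B_1.
\end{equation}
We consider the $\Gamma$-invariant flows with initial data
$$\Sigma_0=\Phi_\delta(C_\eps),\qquad0<|\eps|\le\delta,$$
and denote the maximal existence time by $T=T(\delta,\eps).$

The curve $C_0$ has density at most two. We may apply (\ref{mono}) to the static flow $C_\eps,$ use that $\Phi_\delta$ is $(1+C\delta)$-bi-Lipschitz, and then apply (\ref{mono}) to $\Sigma_t.$ This gives $\tau_0\in(0,1)$ such that, for small $\delta,$
\begin{equation}\label{density}
\Theta(\Sigma_t,y,\rho)\le\tfrac52\qquad\text{for all }y,\quad\rho\le\tau_0,\quad t<\min(T,\tau_0).
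\end{equation}
We only consider times in this range. By (\ref{angle}) and (\ref{density}), the hypothesis (\ref{standing}) holds. Constants $C$ are independent of $\delta,\eps,t,$ and of the parameter $\tau$ below. We write $o(1)$ for a quantity tending to zero as $\delta\to0$ with $\tau$ fixed, uniformly in $\eps$ and $t.$

By Proposition \ref{prop:dissipation}, the flow sweeps out a volume of at most $C\delta.$ So $\Sigma_t\to C_0$ as currents when $\delta\to0,$ uniformly in $t.$ Since $\cos\alpha\to1,$ the masses converge as well. By Reshetnyak's continuity theorem, the convergence therefore holds in the sense of oriented varifolds.

Let $Q_c=\{zw=c\}\subset\C^2,$ and let $\omega_0$ be the flat K\"ahler form. Then
\begin{equation}\label{Qarea}
\int_{Q_c\cap B_\rho}\omega_0=2\pi\sqrt{(\rho^4-4|c|^2)_+}.
\end{equation}
Fix a smooth nonincreasing function $\chi,$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty).$ Put
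$$m(t,\rho)=\frac1{\rho^2}\int_{\Sigma_t}\chi\Big(\frac r{4\rho}\Big)\,\omega_0,\qquad\bar m(|c|)=\int_{Q_c}\chi\Big(\frac r4\Big)\,\omega_0.$$
By (\ref{Qarea}), $\bar m$ is nonincreasing, and $\bar m'<0$ on $(0,2).$ For the curve $C_0,$ the quantity $m$ tends to $\bar m(0)$ as $\rho\to0.$ Fix $R_0<\frac14$ so that it exceeds $\bar m(1)$ for $0<\rho\le R_0.$

\begin{defn}[{\it Cf.} the outer energy scale in \cite{waldron}]
The \emph{neck scale} is
$$\lambda(t)=\sup\{\rho\in(0,R_0]:m(t,\rho)\le\bar m(1)\},$$
with $\lambda(t)=0$ if this set is empty.
\end{defn}

Since $\Sigma_t\to C_0,$ we have $\lambda=o(1).$

\begin{lemma}\label{lemma:neck}
\textup{(a)} Consider a sequence of the above flows with $\delta_j\to0,$ times $t_j,$ and positive scales $\rho_j\to0$ with $\rho_j\ge\lambda(t_j).$ A subsequence of $\rho_j^{-1}\Sigma_{t_j}$ converges to some $Q_c$ with $|c|\le1,$ both as oriented varifolds and locally in the Hausdorff sense. If $\rho_j=\lambda(t_j),$ then $|c|=1.$

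\textup{(b)} For small $\delta,$ the function $\lambda$ is positive and smooth in $(\eps,t),$ and
\begin{equation}\label{lambdadot}
\lambda\,|\p_t\lambda|\le C\|H\|_{L^2(\Sigma_t\cap B_{4\lambda})}.
\end{equation}

\textup{(c)} There is $R_1>0$ such that, for small $\delta,$ the surface $\Sigma_t$ misses $B_\lambda,$ and $|z|\ne|w|$ on $\Sigma_t\cap(B_{R_1}\setminus B_{2\lambda}).$
\end{lemma}

\begin{proof}
First let $\rho_j\to0$ be arbitrary. By (\ref{standing}), a subsequence of $\rho_j^{-1}\Sigma_{t_j}$ converges to a locally integral cycle in $\C^2$ calibrated by $\omega_0.$ As above, the convergence holds for oriented varifolds. The supports converge too. Indeed, the area $v(\rho)$ of $\Sigma_t$ in a small ball about one of its points satisfies $v\le2\int\omega\le C(v')^2,$ by Stokes' theorem and the coarea formula, so $v\ge\rho^2/C.$

A locally integral cycle calibrated by $\omega_0$ is a positive holomorphic chain \cite{king}, and it is algebraic if it has quadratic area growth \cite{stoll}. By (\ref{density}), our limit has degree at most two. Its defining polynomial is an eigenvector for $\Gamma,$ so it lies in
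$$\mathrm{span}\{1,zw\},\qquad\mathrm{span}\{z,w^2\},\qquad\text{or}\quad\mathrm{span}\{w,z^2\}.$$
The possible limits other than the curves $Q_c,$ including the empty one, form a compact set disjoint from $\mathcal Q=\{Q_c:|c|\le1\}.$ Fix a metric for the weak topology on oriented varifolds, and let $\kappa>0$ be smaller than the distance between these two sets.

We claim that there is $R_\kappa>0$ such that, for small $\delta,$
$$\dist(\rho^{-1}\Sigma_t,\mathcal Q)<\kappa\qquad\text{for all positive }\rho\in[\lambda(t),R_\kappa].$$
If not, there are counterexamples with $R_j\to0,$ and with $\delta_j\to0$ so fast that $R_j^{-1}\Sigma_{t_j}\to Q_0.$ By continuity, there is $\rho_j\in[\lambda(t_j),R_j]$ at which the distance equals $\kappa.$ The limit at scale $\rho_j$ is then $Q_c$ with $|c|>1.$ But $m(t_j,\rho_j)\ge\bar m(1),$ so $\bar m(|c|)\ge\bar m(1),$ a contradiction. This proves the claim and the first part of (a). The last part follows from $m(t,\lambda)=\bar m(1).$

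Wherever $\lambda>0,$ part (a) shows that $\rho\,\p_\rho m=-2\bar m'(1)+o(1)>0$ at $\rho=\lambda.$ Also $m>\bar m(1)$ on $(\lambda,R_0].$ By the implicit function theorem, $\{\lambda>0\}$ is open and $\lambda$ is smooth there. Since $\omega_0$ is closed,
$$|\p_tm|\le C\rho^{-3}\int_{B_{4\rho}}|H|\,d\mu\le C\rho^{-2}\|H\|_{L^2(B_{4\rho})},$$
which gives (\ref{lambdadot}).

We have $\lambda(0)>0,$ since $o\notin\Sigma_0.$ Suppose that $\lambda$ first vanishes at $t_1<T.$ As $\lambda$ is upper semicontinuous, $\lambda(t)\to0$ when $t\nearrow t_1.$ The flow is smooth at $t_1,$ so $\lambda(t)^{-1}\Sigma_t$ subconverges to a union of at most two affine planes. Such unions lie at a definite distance from $\{Q_c:|c|=1\},$ which contradicts (a) if $\delta$ is small. This proves (b).

For (c), note that $Q_c$ misses $B_{\sqrt2}$ if $|c|=1,$ and contains no point with $|z|=|w|$ and $r=2$ if $|c|\le1.$ Now apply (a) at the scales $\lambda$ and $r/2.$
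\end{proof}

Shrink $R_1$ so that $R_1\le R_0$ and $C_0\cap B_{R_1}$ consists of two smooth discs $D_\pm,$ with $\pm(|z|-|w|)>0$ on $D_\pm\setminus\{o\}.$ From now on, fix
$$0<\tau\le\min(\tau_0/3,\,R_1/2).$$

On the open set $B_2\cup\{|z|\ne|w|\},$ define the smooth function
$$\sigma=\chi\Big(\frac r4\Big)\arsinh\frac{|z|^2-|w|^2}2\ \pm\ \Big(1-\chi\Big(\frac r4\Big)\Big)\arcosh\frac{r^2}2,$$
where $\pm$ is the sign of $|z|-|w|.$ On $Q_c$ with $|c|=1,$ we have $\sigma=\log|z/w|,$ which is harmonic. Put $\sigma_\lambda(x)=\sigma(x/\lambda).$ By Lemma \ref{lemma:neck}(c), this is smooth near $\Sigma_t\cap B_{R_1},$ and $|d\sigma_\lambda|\le C/r$ there. Moreover,
\begin{equation}\label{dsigma}
d\sigma_\lambda=\pm\frac{2r\,dr}{\sqrt{r^4-4\lambda^4}}\qquad(r\ge4\lambda).
\end{equation}
The next lemma says that $\sigma_\lambda$ is nearly harmonic on the entire neck. It requires no lower bound on $\lambda.$

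\begin{lemma}\label{lemma:sigma}
For small $\delta,$ we have
\begin{align}
\int_{\Sigma_t\cap B_\tau}|\tr_\Sigma\n^2\sigma_\lambda|\,d\mu&\le C\left(\tau+\|H\|^2\right)+o(1),\label{sigma1}\\
\int_{\Sigma_t\cap B_\tau}|\n^\perp\sigma_\lambda|^2\,d\mu&\le C\left(1+\|H\|^2\right).\label{sigma2}
\end{align}
\end{lemma}

\begin{proof}
Fix $K\ge8,$ and let $\psi(r)=\chi(r/2\tau)-\chi(r/K\lambda).$ Integrating (\ref{stressdiv}) with $Y=\psi\n\log r,$ and using (\ref{hess}), we obtain
$$2\int\psi\frac{|\n^\perp r|^2}{r^2}\,d\mu=-\int\psi'\frac{|\n^\top r|^2}r\,d\mu-\int\psi\frac{\langle H,\n^\perp r\rangle}r\,d\mu+O(\tau^2).$$
The first term on the right has two parts. The outer part equals $4\pi+O(\tau)+o(1),$ since $\Sigma_t\to C_0.$ The inner part equals $-4\pi+O(K^{-4})+o(1),$ by Lemma \ref{lemma:neck}(a), (\ref{Qarea}), and the Euclidean form of (\ref{stress}) on $Q_c.$ After absorbing the second term,
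\begin{equation}\label{conical}
\int_{\{K\lambda\le r\le\tau\}}\frac{|\n^\perp r|^2}{r^2}\,d\mu\le C\left(K^{-4}+\tau+\|H\|^2\right)+o(1).
\end{equation}
With $K=8,$ this gives (\ref{sigma2}).

For $r\ge K\lambda,$ (\ref{hess}) and (\ref{dsigma}) give
$$|\tr_\Sigma\n^2\sigma_\lambda|\le C\left(\frac{|\n^\perp r|^2}{r^2}+\frac{\lambda^4}{r^6}+1\right).$$
So the contribution of this region to (\ref{sigma1}) obeys the bound (\ref{conical}). The trace of the Euclidean Hessian of $\sigma$ vanishes on the tangent planes of $Q_c$ when $|c|=1.$ By Lemma \ref{lemma:neck}(a), the contribution of $B_{K\lambda}$ is therefore $o(1).$ Since $K$ is arbitrary, (\ref{sigma1}) follows.
\end{proof}

For $8\lambda\le\rho\le\tau,$ let
$$\eta_\rho=\chi(r/\rho)\,d\sigma_\lambda,\qquad M_\rho(t)=\int_{\Sigma_t}\eta_\rho\wedge z\,dw.$$
By (\ref{dsigma}), $\eta_\rho$ is closed. On $\Sigma_t\cap B_{R_1},$ it has a primitive $\sigma^\rho$ which equals $\sigma_\lambda$ for $r\le\rho/2$ and equals a constant $\pm L_\rho$ for $r\ge\rho.$ Here
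$$L_\rho=2\log(\rho/\lambda)+O(1),\qquad L_\rho\ge L_{8\lambda}>0,$$
and $L_{8\lambda}$ is an absolute constant. We define the \emph{normalized period} by
$$Z=\frac i{4\pi\delta}\,\frac{L_\tau}{L_{8\lambda}}\,M_{8\lambda}.$$

\begin{thm}\label{thm:main}
For small $\delta,$ the function $Z$ is continuous in $(\eps,t)$ and never zero. If
\begin{equation}\label{epsb}
\eps=\frac{\delta}{|\log\delta|}(-\tau+ib),\qquad-\tau\le b\le\tau,
\end{equation}
then for all $t\le2\tau$ with $t<T,$ we have
\begin{equation}\label{law}
\big|Z-(t-\tau+ib)\big|\le C\tau^{5/4}+o(1).
\end{equation}
\end{thm}

\begin{proof}
Continuity follows from Lemma \ref{lemma:neck}(b)--(c). On $Q_c,$ we have $z\,dw=-c\,dz/z.$ Hence Lemma \ref{lemma:neck}(a) gives $M_{8\lambda}=-4\pi iL_{8\lambda}\lambda^2(c+o(1)),$ where $Q_c$ approximates $\lambda^{-1}\Sigma_t.$ That is,
\begin{equation}\label{Zsize}
Z=\delta^{-1}L_\tau\lambda^2\,(c+o(1)),\qquad|c|=1.
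\end{equation}
In particular, $Z\ne0.$ The surface $|\eps|^{-1/2}\Sigma_0$ is $o(1)$-close to $Q_{\eps/|\eps|}.$ Comparing distances to the origin gives $\lambda(0)^2=(1+o(1))|\eps|,$ and then $c=\eps/|\eps|+o(1).$ Under (\ref{epsb}), we also have $L_\tau=(1+o(1))|\log\delta|$ at $t=0.$ Therefore
\begin{equation}\label{Z0}
Z(0)=-\tau+ib+o(1).
\end{equation}

Next we compare $Z$ with $M_\tau.$ The function $\varphi=\sigma^\tau-(L_\tau/L_{8\lambda})\sigma^{8\lambda}$ vanishes for $r\ge\tau,$ and $|\varphi|\le C(1+\log(\tau/r))$ on $\Sigma_t\cap B_\tau.$ By Stokes' theorem and (\ref{standing}),
$$\int d\varphi\wedge z\,dw=-\int\varphi\,G\,d\mu=O(\delta\tau^2).$$
Thus
\begin{equation}\label{ZM}
Z=\frac i{4\pi\delta}M_\tau+O(\tau^2).
\end{equation}

We now differentiate $M_\tau.$ Write $\eta=\eta_\tau$ and $\chi_\tau=\chi(r/\tau).$ Since $d(\eta\wedge z\,dw)=-\eta\wedge\Omega,$ Cartan's formula gives
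$$\frac{dM_\tau}{dt}=\int\p_t\eta\wedge z\,dw-\int\eta(H)\,G\,d\mu+\int\eta\wedge\iota_H\Omega.$$
Insert (\ref{flux}). The exact term drops out because $\eta$ is closed, and the last term contributes $O(\delta\tau^2).$ We integrate $\int\eta\wedge*dG$ by parts, using (\ref{stressdiv}). The result is
\begin{equation}\label{Mdot}
\frac{dM_\tau}{dt}=-\int G\,\langle\n^\top\chi_\tau,\n\sigma_\lambda\rangle\,d\mu+E_1+E_2+E_3+O(\delta\tau^2),
\end{equation}
where
\begin{gather*}
E_1=\int\p_t\eta\wedge z\,dw,\qquad E_2=-\int G\left(\chi_\tau\tr_\Sigma\n^2\sigma_\lambda+2\eta(H)\right)d\mu,\\
E_3=2i\int\eta\wedge G\,d\cos\alpha.
\end{gather*}

By (\ref{dsigma}) and scaling, $|\p_t\eta|\le C|\p_t\lambda|\lambda^3r^{-5}$ on $\Sigma_t.$ So (\ref{standing}) and (\ref{lambdadot}) give
$$|E_1|\le C\lambda|\p_t\lambda|\le C\|H\|_{L^2(B_{4\lambda})}.$$
Lemma \ref{lemma:sigma} gives
$$|E_2|\le C\delta\left(\tau+\|H\|+\|H\|^2+o(1)\right).$$
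For $E_3,$ we use (\ref{HN}) on $B_{4\lambda}.$ Outside this ball, $\eta$ is $\pm$ a radial multiple of $dr,$ of size at most $C/r,$ and the sign is constant on each circle of a level set. So Proposition \ref{prop:angular} applies, and
$$|E_3|\le C\delta^2\|N\|+C\delta\left(\|N\|^2+\delta^2\right).$$
Integrate these bounds in time, and apply H\"older's inequality and Proposition \ref{prop:dissipation}. For $E_1,$ we use the second estimate of that proposition together with $\sup_t\lambda=o(1).$ We obtain
\begin{equation}\label{errors}
\int_0^t\big(|E_1|+|E_2|+|E_3|\big)\,dt'\le\delta\left(C\tau^2+o(1)\right).
\end{equation}

It remains to evaluate the first term of (\ref{Mdot}), which is supported in $\{\tau/2\le r\le\tau\}.$ Take any sequence with $\delta_j\to0$ and $t_j\to t_\infty\le2\tau,$ where $t_j<T_j.$ Since $|G|\le C\delta,$ the measures $\delta^{-1}G\,d\mu\,dt$ subconverge on $B_{R_1}\times[0,t_\infty)$ to $\gamma\,d\mu_{C_0}\,dt,$ with $|\gamma|\le C.$ For a test function $\varphi$ supported in $B_{R_1}\setminus\{o\},$ we have
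$$\frac d{dt}\int\varphi\,G\,d\mu=\int\big(\p_t\varphi+d\varphi(H)\big)G\,d\mu-\int d\varphi\wedge\iota_H\Omega.$$
Use (\ref{flux}) and integrate by parts as before. The terms containing $H$ or $d\cos\alpha$ have time integrals $O(\delta^2).$ Dividing by $\delta$ and passing to the limit, we find that
$$\p_t\gamma-\Delta\gamma=\dv F\quad\text{on }D_\pm\setminus\{o\},\qquad|F|\le C,$$
in the sense of distributions. By (\ref{Phi}), the initial value is given by $\gamma_0\,d\mu=\frac12dz\wedge d\bar z.$ This is smooth on each disc, and at $o$ it equals $-i$ on $D_+$ and $0$ on $D_-.$

Logarithmic cutoffs at $o$ have gradient and Laplacian tending to zero in $L^1.$ As $\gamma$ and $F$ are bounded, the equation therefore holds on all of $D_\pm.$ The interior H\"older estimate for the heat equation, up to the initial time, now gives
$$|\gamma+i|\le C\tau^{1/4}\ \text{ on }D_+\cap B_\tau,\qquad|\gamma|\le C\tau^{1/4}\ \text{ on }D_-\cap B_\tau.$$
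The weight $-\langle\n^\top\chi_\tau,\n\sigma_\lambda\rangle$ converges to a function of one sign on each disc $D_\pm,$ with integral $\pm4\pi+O(\tau).$ Since the sequence was arbitrary, (\ref{Mdot}) and (\ref{errors}) yield
$$M_\tau(t)-M_\tau(0)=\delta\left(-4\pi i\,t+O(\tau^{5/4})+o(1)\right).$$
Together with (\ref{Z0}) and (\ref{ZM}), this proves (\ref{law}).
\end{proof}

\begin{cor}[{\it Cf.} Theorem \ref{thm:pinch}]\label{cor:pinch}
If $\tau$ is sufficiently small, and $\delta$ is sufficiently small depending on $\tau,$ then one of the flows (\ref{epsb}) has $\tau/2\le T\le3\tau/2.$ It is embedded for $t<T,$ and converges smoothly away from $o$ to an embedded symplectic surface $\Sigma_T.$ Near $o,$ the closure of $\Sigma_T$ consists of two symplectic $C^1$ discs meeting transversely.
\end{cor}

\begin{proof}
Choose the parameters so that the right side of (\ref{law}) is at most $\tau/2.$ Suppose that $T>2\tau$ for all $b.$ Then $Z$ maps the square $\{|b|\le\tau,\ 0\le t\le2\tau\}$ continuously to $\C\setminus\{0\}.$ By (\ref{law}), its restriction to the boundary winds once around the origin. This is impossible, so $T\le2\tau$ for some $b.$

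We next show that the flow is regular away from $o.$ Given $\eps'>0,$ choose $\theta>0$ so small that $\Theta(\,\cdot\,,y,\rho)\le1+\eps'$ for all $\rho\le\theta|y-o|,$ for each of the surfaces $Q_c\subset T_oX$ ($c\in\C$), $C_0,$ and $\Sigma_0.$ This is possible uniformly in $\delta$ and $\eps,$ because $P$ is the product of two local holomorphic coordinates near $o.$ For small $\delta,$ it follows that
$$\Theta(\Sigma_t,y,\theta|y-o|)\le1+2\eps'\qquad\text{for all }t<T,\ y\ne o.$$
Indeed, along a sequence of counterexamples, either $y_j$ stays away from $o$ and the surfaces converge to $C_0,$ or $y_j\to o.$ In the second case, Lemma \ref{lemma:neck} shows that their limit at the scale $|y_j-o|$ is empty or is some $Q_c.$ Both cases contradict the choice of $\theta.$

By (\ref{mono}), going back to time zero if necessary, we obtain $\Theta(\Sigma_t,y,\rho)\le1+\eps_W$ for all $\rho\le\theta|y-o|,$ provided that $\eps'$ and $\theta$ are small. Hence $\Sigma_t$ is embedded. By Theorem \ref{thm:white}, $|A|\,|f-o|$ stays bounded as $t\nearrow T,$ so the flow converges smoothly away from $o.$

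Since the curvature blows up at $T,$ Lemma \ref{lemma:neck}(c) forces $\liminf\lambda(t)=0.$ By (\ref{lambdadot}), $\lambda^2$ has finite variation, so $\lambda(t)\to0.$ Then $Z\to0$ by (\ref{Zsize}), and (\ref{law}) gives $|T-\tau|\le\tau/2.$

Finally, we identify the tangent flows at $(o,T),$ following the method of \cite{neves07}. Let $\mathcal G$ be centered there. Formula (\ref{weighted}), with $\varphi=1$ and $\varphi=1-\cos\alpha,$ gives
\begin{equation}\label{finite}
\int_0^T\!\!\int\left(\mathcal D+|N|^2\right)\mathcal G\,d\mu\,dt<\infty.
\end{equation}
So each tangent flow is a static minimal cone. By the preceding estimates, the convergence is smooth and of multiplicity one away from the origin, up to and including the final time. The cone is therefore a union of planes, and there are at most two by (\ref{density}). By Lemma \ref{lemma:neck}, one plane lies in $\{|z|\ge|w|\}$ and one in $\{|z|\le|w|\}.$ Both are $\Gamma$-invariant and symplectic, so they have the form
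$$w=c_+\bar z,\qquad z=c_-\bar w,\qquad|c_\pm|<1.$$
On these planes, $G$ takes the values $G_\pm=\mp2ic_\pm/(1+|c_\pm|^2),$ which determine $c_\pm.$

Taking the exterior derivative of (\ref{flux}) gives $(\p_t-\Delta)G=O(|N|^2+1)$ on $B_1.$ The same bound holds for $\chi(r)G$ and $\chi(r)G^2.$ By (\ref{weighted}) and (\ref{finite}), the integrals of these functions against $\mathcal G$ converge as $t\nearrow T.$ Hence $G_++G_-$ and $G_+^2+G_-^2$ are the same for all tangent flows, which leaves at most two possible cones. The set of limits of $\rho^{-1}\Sigma_T$ as $\rho\to0$ is connected, so the cone is unique. Thus $\Sigma_T$ is, near $o,$ a union of two graphs over punctured discs in these planes, with gradients tending to zero at the origin.
\end{proof}

\section{Arbitrary isotopy classes}\label{sec:all}

Let $X$ be any compact K\"ahler--Einstein surface, and $\Sigma\subset X$ a closed embedded symplectic surface. Working with one component, we may assume that $\Sigma$ is connected. Let $\pi:\mathcal N\to\Sigma$ be a tubular neighborhood, and fix a complex structure $j$ on $\Sigma$ compatible with its orientation. For a smooth map $f:\Sigma\to X,$ put
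$$\p f=\tfrac12(df-J\circ df\circ j).$$
This is a section of the rank-two complex bundle $f^*TX\otimes K_\Sigma.$ It is nonzero wherever $f^*\omega>0.$

\begin{lemma}\label{lemma:loop}
For each small $\kappa>0,$ there is a family of smooth maps $f_a:\Sigma\to\mathcal N,$ depending continuously on a point $a$ of a closed disc $D,$ with the following properties.
\begin{enumerate}
\item[(i)] Each $\pi\circ f_a$ has degree one. As $\kappa\to0,$ the images converge to $\Sigma$ in the Hausdorff sense and their area measures converge weakly to that of $\Sigma,$ uniformly in $a.$
\item[(ii)] We have $f_a^*\omega>0$ except at one interior point of $D\times\Sigma.$ There, $\p f$ has a zero of index $\pm1.$
\item[(iii)] The circle $\p D$ is a union of two closed arcs. On the first, the maps $f_a$ are embeddings, symplectically isotopic to $\Sigma.$ The second is a segment of a solution of (\ref{mcf}), of duration at most $\kappa.$
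\end{enumerate}
\end{lemma}

\begin{proof}
See Appendix \ref{app:loop}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Choose $\tau<T_0/2$ small, and then $\kappa<\tau$ small depending on $\tau.$ Suppose that all the embeddings on the first arc have lifespan greater than $2\tau.$ The second arc starts at an endpoint of the first, so every $f_a$ with $a\in\p D$ flows smoothly on $[0,\tau].$ These flows depend continuously on $a,$ and they are symplectic by (\ref{angle}). We shall derive a contradiction.

Let $\Sigma_t'$ be one of these flows. By (\ref{mono}), each $y\in\Sigma'_t$ satisfies
$$1\le e^{Ct}\,\Theta(\Sigma'_0,y,\sqrt t).$$
This confines the flow to $\mathcal N$ for $t\le\tau.$ At $t=\tau,$ it also shows that $\dist(y,\Sigma)/\sqrt\tau$ is as small as we wish, by (i). Similarly, (\ref{mono}) gives $\Theta(\Sigma'_t,y,\rho)\le1+\eps_W$ for all $y,$ all $t\in[\tau/2,\tau],$ and all $\rho\le\sqrt\tau.$ So $|A|\le C/\sqrt\tau$ at time $\tau,$ by Theorem \ref{thm:white}.

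These two bounds imply that the tangent planes of $\Sigma'_\tau$ are close to those of $\Sigma.$ The projection $h_a=\pi\circ f_a(\tau)$ is therefore a covering of degree one, hence an orientation-preserving diffeomorphism. Moreover, $\Sigma'_\tau$ is a $C^1$-small normal graph. Shrinking this graph deforms $f_a(\tau)$ to $h_a$ through symplectic immersions.

Attach these deformations to $D.$ We obtain a disc of maps $\Sigma\to\mathcal N,$ still satisfying (ii), whose boundary is a loop $h_a$ in $\Diff(\Sigma).$ Composing with $\pi$ shows that this loop is contractible among continuous maps of $\Sigma.$

By Smale \cite{smale} and Earle and Eells \cite{earleeells}, the identity component of $\Diff(\Sigma)$ retracts onto $SO(3)$ in genus zero, onto the translations in genus one, and onto a point otherwise. In genus one, loops are detected by evaluation at a point, so our loop is trivial. In every genus, then, its double is contractible in $\Diff(\Sigma).$ Pass to a double cover of the disc, branched away from the exceptional parameter, and cap it off with diffeomorphisms. This gives a family
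$$F:S^2\times\Sigma\to\mathcal N$$
for which $\p f$ has exactly two zeros, of the same index. Hence
\begin{equation}\label{c2}
c_2(F^*TX\otimes K_\Sigma)=\pm2.
\end{equation}

On the other hand, $F^*TX$ is pulled back from $\Sigma$ by $\pi\circ F.$ So $c_2(F^*TX)=0,$ and $c_1(F^*TX)$ is a multiple of $u=(\pi\circ F)^*u_\Sigma,$ where $u_\Sigma$ generates $H^2(\Sigma).$ Write $u=u_\Sigma+l\,u_{S^2}.$ Since $u^2=0,$ we have $l=0.$ Thus $c_1(F^*TX)$ and $c_1(K_\Sigma)$ are both multiples of $u_\Sigma,$ and
$$c_2(F^*TX\otimes K_\Sigma)=c_2(F^*TX)+c_1(F^*TX)\,c_1(K_\Sigma)+c_1(K_\Sigma)^2=0.$$
This contradicts (\ref{c2}).
\end{proof}

\appendix

\section{Proof of Lemma \ref{lemma:flux}}\label{app:flux}

The computation expresses the classical relation between $H$ and the $\bar\p$-derivative of the Gauss map. From the definition of $N_j,$
$$H=IN_1+N_2,$$
which gives the first inequality of (\ref{HN}). If $\beta$ is a self-dual $2$-form and $\xi$ is normal, then
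$$\beta(e_2,\xi)=\beta(e_1,I\xi),\qquad\beta(e_1,\xi)=-\beta(e_2,I\xi).$$
Hence
$$\beta(A(e_j,e_1),e_2)+\beta(e_1,A(e_j,e_2))=\beta(e_1,N_j).$$
Both $\omega$ and $\Omega$ are self-dual. Writing $DG=dG-G\vartheta,$ we obtain
\begin{equation}\label{derivs}
d\cos\alpha\,(e_j)=\omega(e_1,N_j),\qquad DG(e_j)=\Omega(e_1,N_j).
\end{equation}

Choose the normal frame so that $Je_1=\cos\alpha\,e_2+\sin\alpha\,e_3.$ Then
$$Je_2=-\cos\alpha\,e_1-\sin\alpha\,e_4,\qquad Je_3=\cos\alpha\,e_4-\sin\alpha\,e_1,\qquad Je_4=-\cos\alpha\,e_3+\sin\alpha\,e_2.$$
The second inequality of (\ref{HN}) follows from (\ref{derivs}). Put $p=\Omega(e_1,e_3)$ and $q=\Omega(e_1,e_4).$ The relation $\Omega(e_1,Jv)=i\Omega(e_1,v),$ for $v=e_2,e_3,e_4,$ reads
$$-q\sin\alpha=iG,\qquad q\cos\alpha=ip,\qquad-p\cos\alpha+G\sin\alpha=iq.$$
The first equation and (\ref{derivs}) give the stated bounds on $G$ and $dG.$ The other two show that
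\begin{equation}\label{rotate}
\Omega(e_1,I\xi)=i\big(\cos\alpha\,\Omega(e_1,\xi)-G\,\omega(e_1,\xi)\big)
\end{equation}
for $\xi=e_3,e_4,$ and hence for all normal $\xi.$ Finally,
\begin{align*}
\Omega(H,e_1)&=-\Omega(e_1,N_2)-\Omega(e_1,IN_1),\\
\Omega(H,e_2)&=-\Omega(e_1,IH)=\Omega(e_1,N_1)-\Omega(e_1,IN_2).
\end{align*}
With the convention $*e^1=e^2,$ (\ref{derivs}) and (\ref{rotate}) turn these equations into
$$\iota_H\Omega=*DG-i\,(\cos\alpha\,DG-G\,d\cos\alpha),$$
which is (\ref{flux}).

\section{Proof of Lemma \ref{lemma:loop}}\label{app:loop}

Choose a Darboux chart in which $\Sigma=\C\times\{0\}.$ We construct a family of maps $\C\to\C^2$ that are standard outside a compact set, and insert it into the chart at a scale much smaller than $\kappa.$ Since the family has fixed $C^1$ bounds before rescaling, (i) will hold.

\subsection{The model}
Write $s=|z|^2,$ and consider maps
$$f(z)=\left(u(s)\,z,\ v(s)\,\frac{z^2}s\right),$$
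where $u$ is complex-valued, $v$ is real-valued, and $v(s)/s$ is smooth. A direct computation gives
$$f^*\omega_0=E'(s)\,\omega_0,\qquad E=s|u|^2+2v^2=|f_1|^2+2|f_2|^2.$$
If $E'>0,$ then $f$ is a symplectic immersion, and $f(z)=f(z')$ implies $|z|=|z'|.$ If in addition $u$ never vanishes, then $f$ is an embedding.

Choose $v$ with compact support such that $v=s$ on $[0,1],$ $0\le v\le2,$ and $v'\ge-\frac1{10}.$ Choose a nondecreasing function $u_0$ with $u_0=s$ on $[0,\frac12]$ and $u_0=1$ on $[1,\infty).$ For $a\in\C$ with $|a|\le a_0<\frac18,$ define $f_a$ by
$$u=u_0(s)+a\,\chi(s)+i\psi(s).$$
Here $\psi$ is real, $C^1$-small, supported in $[a_0/2,2a_0],$ and satisfies $\psi(a_0)=\psi'(a_0)=0.$

First take $\psi=0.$ For $s\le\frac12,$ we have $E'\ge|a+s|^2+3s.$ For $s\ge\frac12,$ we have $E'>0$ and $u\ne0$ if $a_0$ is small. Thus $E'>0$ except at $(a,s)=(0,0),$ and this persists for $C^1$-small $\psi.$ Near that point, the standard complex structures give
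$$\p f_a=(a+2|z|^2,\ 2z)\,dz,$$
which has a nondegenerate zero. The index is unchanged when the standard structures are deformed to $j$ and $J$ through compatible ones. This proves (ii).

The function $|s+i\psi(s)|$ is strictly increasing. So, on the circle $|a|=a_0,$ the function $u$ has a zero only for $a=-a_0,$ and then only at $s=a_0.$ All other maps on this circle are embeddings.

They are also symplectically isotopic to $\Sigma.$ It suffices to check this for $a=a_0,$ where $\operatorname{Re}u>0.$ For $0\le\theta\le1,$ replace $|u|^2,$ $\arg u,$ and $v$ by $\theta^2|u|^2+1-\theta^2,$ $\theta\arg u,$ and $\theta v.$ Then $E$ becomes $\theta^2E+(1-\theta^2)s,$ and $u$ remains nonzero.

\subsection{Crossing by the flow}
Let $f_*=f_{-a_0}.$ Its double points are $f_*(z)=f_*(-z)$ for $|z|^2=a_0.$ At such a point, the two tangent planes span the hyperplane
$$\ker\ell_z,\qquad\ell_z(\xi_1,\xi_2)=\operatorname{Im}(\xi_1\bar z).$$
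Call a vector field $V$ along $f_*$ \emph{positive} if $\ell_z(V(z))>0$ whenever $|z|^2=a_0.$ Positive fields form a convex cone. The derivative $V_0$ of $f_a$ along the circle $|a|=a_0,$ suitably oriented, is positive, since it is a positive multiple of $(iz,0)$ on the double curve.

We claim that if $V$ is positive and $\nu\ne0$ is small, then any map of the form
\begin{equation}\label{perturb}
\exp_{f_*}\big(\nu V+O(\nu^2)\big),\qquad\text{with the error measured in }C^1,
\end{equation}
is an embedding, uniformly for $V$ in compact families. Indeed, a double point $(z',z'')$ must be near the curve $\{(z,-z):|z|^2=a_0\}.$ The map $f_*(z')-f_*(z'')$ has rank three along this curve, so $(z',z'')$ lies within $O(\nu)$ of one of its points $(z,-z).$ Apply $\ell_z$ to the double point equation. The linear terms in $z'-z$ and $z''+z$ vanish, leaving
$$\nu\big(\ell_z(V(z))+\ell_{-z}(V(-z))\big)=O(\nu^2).$$
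This is impossible for small $\nu\ne0,$ which proves the claim.

Now fix the scale of insertion, and let $H$ be the mean curvature of $f_*$ in the metric of $X.$ In polar coordinates, $H=g^{kl}\p_k\p_lf_*$ up to tangential terms and terms depending only on the $1$-jet of $f_*.$ On the double curve, therefore,
$$\ell_z(H(z))=g^{ss}a_0\,\psi''(a_0)+O(1),$$
where neither $g^{ss}>0$ nor the last term depends on $\psi.$ We can make $\psi''(a_0)$ arbitrarily large while keeping $\psi$ small in $C^1.$ So we may assume that $H$ is positive.

For small $\nu>0,$ the flow starting from $\exp_{f_*}(-\nu H)$ reaches $\exp_{f_*}(\nu H+O(\nu^2))$ at time $2\nu.$ Remove from our circle of maps the short arc through $f_*$ with endpoints $\exp_{f_*}(\pm\nu V_0+O(\nu^2)).$ Replace it by this segment of the flow, joined to the two endpoints by straight lines in the chart $\exp_{f_*}.$ The joining maps have the form (\ref{perturb}), so they are embeddings.

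The entire modification takes place in a small convex neighborhood of $f_*,$ consisting of symplectic immersions. It therefore extends to the disc without affecting (i) or (ii). Taking $2\nu\le\kappa$ gives (iii).

\begin{thebibliography}{99}

\bibitem{chenli} J. Chen and J. Li, \emph{Mean curvature flow of surface in $4$-manifolds}, Adv. Math. \textbf{163} (2001), 287--309.

\bibitem{chentian} J. Chen and G. Tian, \emph{Moving symplectic curves in K\"ahler--Einstein surfaces}, Acta Math. Sin. (Engl. Ser.) \textbf{16} (2000), 541--548.

\bibitem{earleeells} C. J. Earle and J. Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. \textbf{3} (1969), 19--43.

\bibitem{gromov} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem{hanli} X. Han and J. Li, \emph{The mean curvature flow approach to the symplectic isotopy problem}, Int. Math. Res. Not. (2005), no. 26, 1611--1620.

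\bibitem{hanliyang} X. Han, J. Li, and L. Yang, \emph{Symplectic mean curvature flow in $\CP^2$}, Calc. Var. Partial Differential Equations \textbf{48} (2013), 111--129.

\bibitem{huisken} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. \textbf{31} (1990), 285--299.

\bibitem{king} J. R. King, \emph{The currents defined by analytic varieties}, Acta Math. \textbf{127} (1971), 185--220.

\bibitem{lotayoliveira} J. D. Lotay and G. Oliveira, \emph{Neck pinch singularities and Joyce conjectures in Lagrangian mean curvature flow with circle symmetry}, arXiv:2305.05744.

\bibitem{lss} J. D. Lotay, F. Schulze, and G. Sz\'ekelyhidi, \emph{Neck pinches along the Lagrangian mean curvature flow of surfaces}, arXiv:2208.11054.

\bibitem{neves07} A. Neves, \emph{Singularities of Lagrangian mean curvature flow: zero-Maslov class case}, Invent. Math. \textbf{168} (2007), 449--484.

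\bibitem{neves13} A. Neves, \emph{Finite time singularities for Lagrangian mean curvature flow}, Ann. of Math. (2) \textbf{177} (2013), 1029--1076.

\bibitem{sieberttian} B. Siebert and G. Tian, \emph{On the holomorphicity of genus two Lefschetz fibrations}, Ann. of Math. (2) \textbf{161} (2005), 959--1020.

\bibitem{smale} S. Smale, \emph{Diffeomorphisms of the $2$-sphere}, Proc. Amer. Math. Soc. \textbf{10} (1959), 621--626.

\bibitem{stoll} W. Stoll, \emph{The growth of the area of a transcendental analytic set. I, II}, Math. Ann. \textbf{156} (1964), 47--78 and 144--170.

\bibitem{sz} G. Sz\'ekelyhidi, \emph{Generic neck pinch singularities along 2D Lagrangian mean curvature flow}, arXiv:2602.15771.

\bibitem{waldron} A. Waldron, \emph{Strict type-II blowup in harmonic map flow}, arXiv preprint, December 2021.

\bibitem{wang} M.-T. Wang, \emph{Mean curvature flow of surfaces in Einstein four-manifolds}, J. Differential Geom. \textbf{57} (2001), 301--338.

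\bibitem{white} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. (2) \textbf{161} (2005), 1487--1519.

\end{thebibliography}

\end{document}
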